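# The number of isogeny classes of abelian varieties over a fixed finite field

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give an asymptotic formula, as $g\to\infty$, for the number of isogeny classes of $g$-dimensional abelian varieties over a fixed finite field. We prove Lee's conjecture that almost all of these classes are simple, and we determine the limiting distribution of the $p$-rank. The main step is an asymptotic formula for the number of monic integer polynomials of large degree with all roots in a fixed interval or disc of capacity greater than 1. The count is asymptotic to the volume of the corresponding coefficient body times a theta series of infinite rank.

## 1. Introduction

Let $q=p^a$ be a prime power. Let $m_q(g)$ be the number of isogeny classes of $g$-dimensional abelian varieties over $\mathbb F_q$, and let $s_q(g)$ be the number of simple ones. Put
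$$v_g=\frac{2^g}{g!}\prod_{j=1}^g\Big(\frac{2j}{2j-1}\Big)^{g+1-j}=g^{-g/2+o(g)}. \tag{1}$$

### Previous results

DiPippo and Howe [DH] proved that $m_q(g)\sim(1-1/p)\,v_g\,q^{g(g+1)/4}$ when $g$ is fixed and $q\to\infty$. Their error term is useful only when $q$ exceeds roughly $6^{2g^2}$.

For fixed $q$, their lower bound [DH, Theorem 1.3] and the upper bound of Lipnowski and Tsimerman [LT] give
$$g^{-g+o(g)}\le m_q(g)\,q^{-g(g+1)/4}\le g^{g+o(g)}.$$
As far as I know, no earlier result determines $m_q(g)$ more precisely than up to a factor $e^{O(g\log g)}$. Lee [L] proved that $\limsup_g s_q(g)/m_q(g)=1$ and conjectured that the limit is 1 [L, Conjecture 1.4].

Algebraic integers with all conjugates in a disc were counted by Calegari and Huang [CH] for fixed degree and growing radius. For fixed and quite general sets, Orloski and Sardari [OS] determine the logarithm of the number of algebraic integers of degree $n$ with prescribed distribution of conjugates, up to an error $O(n^{2-\delta})$.

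### New results

For $s\ge0$, let $\mathcal H_s\subset(p\mathbb Z_p)^s$ be the set of polynomials $D=x^s+d_1x^{s-1}+\dots+d_s$ such that $a\mid \operatorname{ord}_pH(0)$ for every monic irreducible factor $H$ of $X^sD(X+q/X)$ over $\mathbb Q_p$. Using the Haar probability measure on $\mathbb Z_p^s$, put
$$\kappa_{q,s}=(1-1/p)\operatorname{meas}(\mathcal H_s),\qquad \kappa_q=\sum_{s\ge0}\kappa_{q,s}.$$
Then $\kappa_{q,0}=1-1/p\le\kappa_q\le1$. For prime fields, $\kappa_{p,s}=(1-1/p)p^{-s}$ and $\kappa_p=1$.

**Theorem A.** *Fix $q$. As $g\to\infty$,*
$$m_q(g)\sim s_q(g)\sim\kappa_q\,\Theta(q)\,v_g\,q^{g(g+1)/4}.$$
*The proportion of classes of $p$-rank $g-s$ tends to $\kappa_{q,s}/\kappa_q$. The constant $\Theta(q)$ is the series (3) below for the interval $[-2\sqrt q,2\sqrt q]$, and*
$$\big|\Theta(q)-1-2e^{-4\pi^2q}\big|\le5e^{-5\pi^2q}.$$

In particular Lee's conjecture holds. Also $\Theta(q)>1$, so the prediction by volume is asymptotically wrong for every $q$, although $\Theta(2)-1$ is only about $10^{-34}$.

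For the general counting theorem, fix $x_0\in\mathbb R$ and $R>1$, and let $\Sigma=x_0+R\Sigma_0$. We treat two cases. Put $\eta_k=1$ for even $k$ and $\eta_k=0$ for odd $k$.

| Case | $\Sigma_0$ | monic polynomial $\phi_k$, $k\ge1$ | $\mu_k$ | $\sigma_k^2$ |
|---|---|---|---|---|
| I | $[-2,2]$ | $\phi_k(2\cos\theta)=2\cos k\theta$ | $-\eta_k$ | $2k$ |
| D | closed unit disc | $\phi_k(y)=y^k$ | $0$ | $k$ |

In both cases $\phi_0=1$. Let $v_n$ be the volume, in coefficient space, of the set of monic real polynomials of degree $n$ with all roots in $\Sigma_0$, with $v_0=1$. In Case I it is given by (1), by [DH]. In Case D, Fam's formula [F] says that $v_n/v_{n-1}=2^n/\big(n\binom{n-1}{\lfloor(n-1)/2\rfloor}\big)$. In both cases
$$2/n\le v_n/v_{n-1}\le4. \tag{2}$$
The corresponding volume for $\Sigma$ is $V_n=v_nR^{n(n+1)/2}$.

Let $M_d(x)=\frac1d\sum_{e\mid d}\mu(d/e)x^e$ be the necklace polynomials, where $\mu$ is the Möbius function. Let $\mathcal M$ be their $\mathbb Z$-span. For $f\in\mathcal M$, write $f(x_0+Ry)=\sum_{k\ge0}f_k\phi_k(y)$, and define
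$$\Theta_n=\sum_{f\in\mathcal M}\exp\Big(-2\pi^2\sum_{k\ge1}\sigma_k^2f_k^2\Big)\cos\Big(2\pi\Big(nf_0+\sum_{k\ge1}\mu_kf_k\Big)\Big). \tag{3}$$

**Theorem B.** *Fix $\Sigma$ and integers $M\ge1$, $J\ge0$. Consider monic integer polynomials of degree $n$ with all roots in $\Sigma$ and with the coefficients of $1,x,\dots,x^{J-1}$ in prescribed classes modulo $M$. As $n\to\infty$, their number is*
$$(\Theta_n+o(1))\,M^{-J}\,V_n.$$
*The numbers $\Theta_n$ lie between two positive constants. Only $o(V_n)$ of these polynomials are reducible.*

For a disc centred at 0 we have $f_0=0$, so $\Theta_n$ is a constant $\Theta>1$. Thus, for every fixed $R>1$, the number of algebraic integers of degree $n$ and house at most $R$ is asymptotic to $\Theta\,n\,v_nR^{n(n+1)/2}$.

### Method

We start from the idea of Götze and Gusakova [GG]: integer polynomials are lattice points in a coefficient body, and in root coordinates Lebesgue measure on that body is the Jacobi ensemble with $\beta=1$. (The underlying Jacobian also appears in [DH].) They use the ensemble to evaluate the main term in fixed degree.

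Here the ensemble also controls the lattice point error as the degree grows. In power-sum coordinates the lattice spacings decrease geometrically. We prove enough Fourier decay to replace sums by integrals one coordinate at a time. The first coordinates stay discrete in the limit, and they produce the theta series.

Throughout, $n$ is large. Positive constants $c,C$ and implied constants may depend on $\Sigma,M,J$.

## 2. Coordinates

Let $P=x^n+a_1x^{n-1}+\dots+a_n$ be real, with roots $x_j=x_0+Ry_j$. Put $t_k=\sum_j\phi_k(y_j)$ for $k\ge1$, and
$$F(z)=\prod_j(1-y_jz+z^2)\quad\text{(Case I)},\qquad F(z)=\prod_j(1-y_jz)\quad\text{(Case D)}.$$
Let $\nu=2$ in Case I and $\nu=1$ in Case D, and let $N=\nu n$. Then
$$F(z)=\prod_{j=1}^N(1-\zeta_jz)=\sum_{k=0}^Nb_kz^k=\exp\Big(-\sum_{k\ge1}\frac{t_kz^k}k\Big),\qquad t_k=\sum_j\zeta_j^k.$$
In Case I, $b_{2n-k}=b_k$.

Each of $(a_k)$, $(b_k)$, $(t_k)$, with $1\le k\le n$, is a global coordinate system. We identify $P$, $F$ and $t=(t_1,\dots,t_n)$. Up to adding polynomials in $a_1,\dots,a_{k-1}$, we have $b_k=R^{-k}a_k$ and $t_k=-\delta_ka_k$, where
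$$\delta_k=kR^{-k}.$$

Let $K$ be the set of $P$ with all roots in $\Sigma$. Equivalently, $F$ has no zero in $|z|<1$. On $K$ we have $|t_k|\le2n$. Let $\mathbb P$ and $\mathbb E$ refer to normalized Lebesgue measure on $K$, which is the same in all three coordinate systems.

Write $\Delta(y)=\prod_{i<j}(y_j-y_i)=\det[\phi_{l-1}(y_j)]_{l,j\le n}$. The Jacobian of the map from roots to coefficients gives
$$\mathbb E H=\frac1{v_n}\sum_s\frac{2^s}{s!}\int H\,|\Delta(y)|. \tag{4}$$
The integral is over $n-2s$ increasing real roots in $\Sigma_0$ and $s$ roots in the upper half of $\Sigma_0$. In Case I only $s=0$ occurs. For each $s$, the argument of $\Delta$ is constant on the domain of integration, away from its zeros. By (2), every event $B$ satisfies
$$\mathbb P(B)\le e^{Cn\log n}\sup_B|\Delta|. \tag{5}$$

### The lattice and the theta series

Taking logarithms verifies the cyclotomic identity
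$$\prod_j(1-x_jz)=\prod_{d\ge1}(1-z^d)^{\sum_jM_d(x_j)}.$$
By induction, $a_1,\dots,a_k$ are integers if and only if $\sum_jM_d(x_j)\in\mathbb Z$ for all $d\le k$. Let $\mathcal M_k$ be the span of $M_1,\dots,M_k$. The condition says that $(t_1,\dots,t_k)$ lies in the affine lattice
$$\Lambda_k=\Big\{t\in\mathbb R^k:\ nf_0+\sum_{l=1}^kf_lt_l\in\mathbb Z\ \text{ for all }f\in\mathcal M_k\Big\}. \tag{6}$$
This definition also makes sense for $k>n$.

The dual lattice consists of the vectors $\mathbf f=(f_1,\dots,f_k)$ with $f\in\mathcal M_k$. Given $f_{l+1},\dots,f_k$, the coordinate $f_l$ ranges over a translate of $\delta_l^{-1}\mathbb Z$. If $\deg f=d\ge1$, then $|f_d|\ge R^d/d$. Hence, with $|\cdot|$ the Euclidean norm,
$$\deg f\le C\log(2+|\mathbf f|),\qquad\#\{f\in\mathcal M:|\mathbf f|\le X\}\le e^{C\log^2(2+X)}. \tag{7}$$
In particular, (3) converges absolutely.

Let $G_l$ be the normal density with mean $\mu_l$ and variance $\sigma_l^2$. By Poisson summation, the part of (3) with $f\in\mathcal M_k$ is
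$$\Theta_n^{(k)}=\sum_{\lambda\in\Lambda_k}\prod_{l\le k}\delta_lG_l(\lambda_l).$$
Summing over the last coordinate shows that $\Theta_n^{(k)}/\Theta_n^{(k-1)}$ lies between the minimum and maximum of the positive periodic function $x\mapsto\delta_k\sum_mG_k(x+m\delta_k)$. Its Fourier series gives
$$\Big|\frac{\Theta_n^{(k)}}{\Theta_n^{(k-1)}}-1\Big|\le2\sum_{m\ge1}e^{-2\pi^2\sigma_k^2m^2/\delta_k^2}. \tag{8}$$
The right side is summable over $k$. Therefore $c\le\Theta_n\le C$.

## 3. Good and bad polynomials

Set
$$\tau=e^{-n^{1/20}},\qquad r=e^{-\tau},\qquad\varepsilon=e^{-n^{2/3}},\qquad\mathcal E(F)=\sum_{k\ge1}\frac{r^{2k}t_k^2}k .$$

Divide the real line into intervals, and the open upper half-plane into squares, of side $\tau^2/n$. Two elements of $K$ belong to the same *cell* if they have the same number of roots $y_j$ in each interval and each square. There are at most $\exp(Cn^{21/20})$ cells.

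Let $F,F'$ be in the same cell, and match their roots. On $|z|\le r$, the ratio of corresponding factors is within $2/n$ of 1. Also $|\phi_l'|\le l^2$ on $\Sigma_0$. Thus
$$\big|\log|F'/F|\big|\le3\quad(|z|\le r),\qquad|t_l-t_l'|\le1\quad(l\le n). \tag{9}$$

Call a cell *good* if it contains some $F$ with $\mathcal E(F)\le n^{23/20}$. Let $K^*$ be the union of the good cells. Every $F\in K^*$ satisfies
$$\big|\log|F(z)|\big|\le Cn^{3/5}\quad(|z|\le r),\qquad|t_l|\le n^{7/10}\quad(1\le l\le2n^{1/10}). \tag{10}$$
By (9), it suffices to check this, with room to spare, when $\mathcal E(F)\le n^{23/20}$. For the first bound, apply Cauchy–Schwarz to $\sum_{k\le\tau^{-2}}r^k|t_k|/k$; the remaining terms contribute $o(1)$. For the second, use $|t_l|\le r^{-l}(l\mathcal E)^{1/2}\le Cn^{5/8}$.

**Lemma 1.** *In the coordinates $(a_k)$, both the volume of $K\setminus K^*$ and its number of integer points are at most $e^{-n}V_n$.*

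*Proof.* Fix $F$ in a cell that is not good. Put
$$e_d=\min\Big\{\int_0^{2\pi}\frac{|G(e^{i\theta})|^2}{|F(re^{i\theta})|^2}\frac{d\theta}{2\pi}:\ \deg G\le d,\ G(0)=1\Big\}.$$
The sequence $e_d$ is nonincreasing, and $e_d\ge1$ by the mean value property. Taking $G=F(rz)$ gives $e_d=1$ for $d\ge N$. Also $e_0\le(1-r)^{-2N}$.

The $e_d$ are the ratios of successive Toeplitz determinants of the weight $w=|F(re^{i\theta})|^{-2}$. The strong Szegő theorem [S, Chapter 6] says that if $\log w=\sum c_ke^{ik\theta}$ is smooth and $c_0=0$, then these determinants tend to $\exp\sum_{k\ge1}k|c_k|^2$. Here $c_k=r^kt_k/k$ for $k\ge1$, so
$$\sum_{d<N}\log e_d=\mathcal E(F)>n^{23/20}.$$

Put $\ell_k=\frac12\log e_{\nu(n-k)}$ for $1\le k\le n$. This sequence is nondecreasing, $0\le\ell_k\le Cn^{21/20}$, and $\sum_k\ell_k\ge\mathcal E(F)/4$. Consequently
$$\sum_k\min(k\log R,\ell_k)\ge cn^{-1/20}\sum_{k>n/2}\ell_k\ge cn^{11/10}.$$

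Suppose $F',F''$ lie in this cell and have the same $a_1,\dots,a_{k-1}$. Then $F'-F''=z^kG$, where $\deg G\le\nu(n-k)$ and $G(0)=R^{-k}(a_k'-a_k'')$. By (9), $|G(rz)|\le C|F(rz)|$ on $|z|=1$. The definition of $e_d$ now gives
$$|a_k'-a_k''|\le CR^ke^{-\ell_k}.$$
Choosing the coefficients one at a time, we see that the volume of the cell and its number of integer points are both at most
$$\prod_{k\le n}(1+CR^ke^{-\ell_k})\le C^nR^{n(n+1)/2}e^{-cn^{11/10}}.$$
Sum over the cells and use $v_n\ge1/n!$. ∎

We next define a map close to the identity that moves polynomials into $K$:
$$TF(z)=\frac{F(rz)+z^{2n}F(r/z)}{1+r^{2n}}\quad\text{(Case I)},\qquad TF(z)=F(rz)\quad\text{(Case D)}.$$
In Case I this is a form of de Bruijn's strip-contracting operator [dB]. In both cases $T$ multiplies $b_k$ by a constant $\gamma_k=1+O(n\tau)$, so $T$ is invertible.

If $F$ has no zero in $|z|\le r$, then $TF\in K$. This is clear in Case D. In Case I, the function $z^{2n}F(r/z)/F(rz)$ has modulus 1 on the unit circle and equals $r^{2n}$ at 0. So its modulus is less than 1 in the open disc, and $TF$ has no zero there.

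**Lemma 2.** *Let $F\in K^*$, and measure distances by the maximum norm in the coordinates $t$.*

1. *If $F'$ is within $\varepsilon$ of $F$, then $TF'\in K$.*
2. *If $G$ is within $\varepsilon$ of $TF$, then $G\in K$.*

*Proof.* By (10), the coefficients of $F$ and $TF$ are at most $e^{Cn^{3/5}}$ in absolute value. Moving $t$ by at most $\varepsilon$ multiplies a polynomial, modulo $z^{n+1}$, by $1+Z$, where the coefficients of $Z$ have absolute sum at most $2n\varepsilon$. So each coefficient moves by at most $\varepsilon e^{Cn^{3/5}}$.

In part 2, put $F'=T^{-1}G$. In both parts, (10) gives $|F'-F|\le\varepsilon e^{Cn^{3/5}}<|F|$ on $|z|\le r$. Thus $F'$ has no zero there, and $TF'\in K$. ∎

## 4. Fourier decay

Let $U$ be either $K$ or $K^*$. For $\xi\in\mathbb R^k$, put
$$\chi_U(\xi)=\mathbb E\Big[\mathbf 1_U\exp\Big(i\sum_{l\le k}\xi_lt_l\Big)\Big].$$
By Lemma 1, $|\chi_K-\chi_{K^*}|\le e^{-n}$.

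The first estimate uses a complex change of variables, in the spirit of Johansson's work on the classical compact groups [J1].

**Lemma 3.** *If $k\le n^{1/10}$, then $|\chi_U(\xi)|\le Ce^{-|\xi|/(8k^3)}+Ce^{-n}$.*

*Proof.* We may take $U=K$ and $\xi\ne0$. Put
$$f(z)=\sum_{l\le k}\xi_lz^l,\qquad u(z)=\operatorname{Im}\big(zf'(z)\big),\qquad h(z)=\frac{u(z)}{nk^3|\xi|}.$$
On the closed unit disc we have $|h|\le1/n$, $|\nabla h|\le1/n$ and $h(\bar z)=-h(z)$. The phase in $\chi_K$ is $\sum_{j\le N}f(\zeta_j)$.

*The contour shift.* Write the nonreal $\zeta$'s as pairs $\rho_je^{\pm i\theta_j}$. In (4), fix the real $\zeta$'s and the moduli $\rho_j$, and integrate over the angles.

- In Case D, the angles range over $[0,\pi]^s$, and the density is a constant times $\Delta(\zeta)$.
- In Case I, they range over $0<\theta_1<\dots<\theta_n<\pi$, and the density is a constant times $\Delta(y)\prod_j\sin\theta_j$. Its square is a constant times $\Delta(\zeta)\prod_j(e^{i\theta_j}-e^{-i\theta_j})$.

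In both cases the density is an entire function of the angles. Its square is a constant times a product of $O(n^2)$ differences $\zeta_i-\zeta_j$, over a multiset of pairs that is stable under conjugation.

Replace each $\theta_j$ by $\theta_j-ih(\rho_je^{i\theta_j})$. The endpoints $0$ and $\pi$ stay fixed, and the integral is unchanged. In Case D this is Cauchy's theorem in each variable. In Case I all variables follow the same path, and an iterated integral of an entire function along a path depends only on its endpoints, as one sees by taking successive primitives. The shift replaces every $\zeta_j$ by $\tilde\zeta_j=\zeta_je^{h(\zeta_j)}$.

*The density.* We have
$$\log\Big|\frac{\tilde\zeta_i-\tilde\zeta_j}{\zeta_i-\zeta_j}\Big|=\operatorname{Re}\frac{\zeta_ih(\zeta_i)-\zeta_jh(\zeta_j)}{\zeta_i-\zeta_j}+O(n^{-2}),$$
because $zh$ and $z(e^h-1-h)$ have Lipschitz constants $O(n^{-1})$ and $O(n^{-2})$. The first term on the right changes sign under conjugation, so these terms cancel in the sum over pairs. Hence the modulus of the density changes by a bounded factor. The differentials contribute a factor at most $(1+1/n)^n$.

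*The phase.* By Taylor's formula,
$$f(\tilde\zeta)=f(\zeta)+h(\zeta)\zeta f'(\zeta)+O\big(k^3|\xi|h(\zeta)^2\big).$$
Thus $\operatorname{Im}\sum_jf(\tilde\zeta_j)=(n+O(1))k^3|\xi|\sum_jh(\zeta_j)^2$, and
$$|\chi_K(\xi)|\le C\,\mathbb E\exp\Big(-\frac{\sum_ju(\zeta_j)^2}{2nk^3|\xi|}\Big). \tag{11}$$

*A lower bound for the sum.* In Case D, suppose that $m>n^{7/10}$ roots have modulus below $1-n^{-3/10}$. Expanding the Vandermonde determinant gives $|\Delta|\le n!\,(1-n^{-3/10})^{m(m-1)/2}$. By (5), this event has probability at most $e^{-n}$. Outside it, and always in Case I,
$$\sum_j(1-|\zeta_j|^{2l})=O(n^{4/5})\qquad(l\le k).$$
With $t_0=N$, it follows that for $1\le l,l'\le k$,
$$\sum_j\operatorname{Im}\zeta_j^l\,\operatorname{Im}\zeta_j^{l'}=\tfrac12\big(t_{|l-l'|}-t_{l+l'}\big)+O(n^{4/5}).$$
On $K^*$, by (10), this $k\times k$ matrix differs from $(N/2)\,\mathrm{Id}$ by $O(n^{9/10})$ in operator norm. Hence $\sum_ju(\zeta_j)^2\ge n|\xi|^2/4$ outside an event of probability at most $2e^{-n}$. Now apply (11). ∎

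**Lemma 4.** *If $n^{1/10}<k\le n^{3/4}$ and $|\xi_k|\ge R^k/k$, then $|\chi_U(\xi)|\le e^{-cnk}$.*

*Proof.* Put $f=\sum_{l\le k}\xi_l\phi_l$, so that the phase is $\sum_jf(y_j)$. Write $f'=k\xi_kQ$, with $Q$ monic of degree $k-1$, and let
$$\Omega=\{y:|Q(y)|>R^{-(k-1)/2}\}.$$
On $\Omega$ we have $|f'|\ge R^{k/2}$. Fix $0<\alpha<1/2$ with $4^\alpha<R^{1/32}$.

Since $U$ is a union of cells, we can split (4) into at most $\exp(Cn^{21/20})$ pieces as follows. In each piece $s$ is fixed, and each integration variable is confined to one of the small intervals or squares, and either to $\Omega$ or to its complement. The real variables remain ordered.

*Pieces with fewer than $\alpha n$ roots in $\Omega$.* There are $m\ge n/2$ roots outside $\Omega$. Compute their Vandermonde determinant using the monic polynomials $Q^jy^i$ with $0\le i<k-1$. At these roots, the polynomial of degree $l$ has modulus at most $2^kR^{-(l-k)/2}$. There are at most $\alpha n^2$ other factors in $\Delta$, each of modulus at most 4. So
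$$|\Delta|\le n!\,C^{nk}R^{-m(m-1)/4}\,4^{\alpha n^2}\le e^{-cn^2}.$$

*The other pieces.* Select all nonreal integration variables confined to $\Omega$. Among the real ones confined to $\Omega$, select those of even index or those of odd index, whichever are more numerous. At least $\alpha n/2$ variables are selected. Once the others are fixed, the selected variables range over a product set.

Expand $\Delta=\det[\phi_{l-1}(y_j)]$ into $n!$ terms. In each term, the integral over the selected variables is a product of integrals of the forms
$$\int_{I\cap\Omega}\phi_l(y)e^{if(y)}\,dy,\qquad\int_{S\cap\Sigma_0\cap\Omega}z^l\bar z^{\,l'}e^{2i\operatorname{Re}f(z)}\,d^2z,$$
where $I\subset\Sigma_0$ is an interval, $S$ is a square, and $l,l'<n$.

The first domain splits into $O(k)$ intervals on which $f'$ is monotone. Integration by parts bounds the integral by $Ckn^2R^{-k/2}$.

Split the second domain according to whether $|\operatorname{Re}f'|\ge|\operatorname{Im}f'|$. Integrate first along horizontal lines where this holds, and along vertical lines elsewhere. Each line meets the relevant part in $O(k)$ intervals on which the derivative of the phase is monotone and has modulus at least $R^{k/2}$. The same bound follows.

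Since $|\phi_l|\le2$ on $\Sigma_0$, the piece contributes at most
$$e^{Cn\log n}\big(Ckn^2R^{-k/2}\big)^{\alpha n/2}\le e^{-cnk}.$$
Finally, $nk>n^{11/10}$, so the number of pieces is absorbed by decreasing $c$. ∎

## 5. The Gaussian limit

Gaussian limits of the following kind are well known for Jacobi ensembles. We need the exact means and the disc case, so we include a proof. It uses Johansson's loop equation method [J2].

**Lemma 5.** *For fixed $k$, the variables $t_1,\dots,t_k$ converge in law under $\mathbb P$ to independent normal variables with means $\mu_l$ and variances $\sigma_l^2$.*

*Proof.* Constants in this proof may depend on $k$.

*Jacobi ensembles.* Let $\beta\in\{1,2\}$ and $b\in\{0,1\}$. Consider $m$ points $u_j=2\cos\theta_j\in[-2,2]$ with density proportional to $|\Delta(u)|^\beta\prod_j(2+u_j)^b$. Let $w$ be the resulting density of the angles. Put $Y_l=\sum_j2\cos l\theta_j$, so that $Y_0=2m$.

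Integrate by parts along the vector field $\sum_j2\sin(k\theta_j)\partial_{\theta_j}$. There are no boundary terms. For a smooth function $H$ of finitely many $Y_l$, we get
$$\mathbb E[HZ_k]=\sum_{l\ge1}l\,\mathbb E\big[\partial_lH\,(Y_{|k-l|}-Y_{k+l})\big], \tag{12}$$
where $Z_k=w^{-1}\sum_j\partial_{\theta_j}(2w\sin k\theta_j)$. Explicitly,
$$Z_k=kY_k+\sum_j2\sin k\theta_j\Big(\cot\theta_j-b\tan\frac{\theta_j}2\Big)+\beta\sum_{i<j}Q(\theta_i,\theta_j),$$
with
$$Q(\theta,\theta')=-\frac{2\sin k\theta\sin\theta-2\sin k\theta'\sin\theta'}{\cos\theta-\cos\theta'}=2\cos k\theta+2\cos k\theta'+4\sum_{l=1}^{k-1}\cos l\theta\cos(k-l)\theta'.$$
The last identity follows by clearing the denominator and telescoping.

The functions $2\sin k\theta\cot\theta$, $\,2\sin k\theta\tan(\theta/2)$ and $Q(\theta,\theta)$ are cosine polynomials of degree at most $k$. Their constant terms are $2\eta_k$, $2(-1)^{k-1}$ and $2\eta_k$. Therefore
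$$Z_k=\beta m(Y_k-\omega_k)+\frac\beta2\sum_{l=1}^{k-1}Y_lY_{k-l}+L_k,\qquad\omega_k=\Big(1-\frac2\beta\Big)\eta_k-\frac{2b}\beta(-1)^k,$$
where $L_k$ is a linear form in $Y_1,\dots,Y_k$ with coefficients independent of $m$.

Take $H=Y_k$ in (12) and use $|Y_l|\le2m$. This gives
$$\mathbb EY_k^2\le C+C\,\mathbb E\Big[|Y_k|\Big(1+\sum_{1\le l<k}|Y_l|\Big)\Big].$$
By induction and Cauchy–Schwarz, $\mathbb EY_k^2=O(1)$ for every fixed $k\ge1$.

Now take $H=e^{i\xi\cdot Y}$. The characteristic function $\chi=\mathbb EH$ satisfies
$$\partial_k\chi=(i\omega_k-2k\xi_k/\beta)\chi+O(1/m),$$
locally uniformly in $\xi$. Integrating from $\chi(0)=1$ shows that the $Y_k$ converge jointly to independent normal variables with means $\omega_k$ and variances $2k/\beta$. The choice $\beta=1$, $b=0$, $m=n$ proves Case I.

*Case D.* We use the classical Hermite–Biehler decomposition. Put $m=\lceil n/2\rceil$, $b=n+1-2m$, and
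$$A=F+z^{n+1}F(1/z),\qquad B=F-z^{n+1}F(1/z).$$
Almost surely, $z^{n+1}F(1/z)/F(z)$ is a Blaschke product of degree $n+1$. So $B/A$ has positive real part in the disc, is imaginary on the circle, and has $n+1$ simple poles there. The Herglotz representation gives
$$A=(1+z)^b\prod_{j\le m}(1-u_jz+z^2),\qquad\frac BA=\sum_{j\le m+b}w_j\frac{1-z^2}{1-u_jz+z^2}.$$
Here $u_1,\dots,u_m\in(-2,2)$ are distinct, $u_{m+1}=-2$ if $b=1$, and the $w_j$ are positive with sum 1. Conversely, any such data give an element $F=(A+B)/2$ of $K$.

We have
$$B=(1-z)(1+z)^{1-b}z^{m+b-1}\sum_jw_j\prod_{i\ne j}(z+1/z-u_i).$$
So for fixed $A$, the polynomial $B$ ranges over a simplex whose volume is a constant times $|\Delta(u_1,\dots,u_{m+b})|$. The map $(u_1,\dots,u_m)\mapsto A$ has Jacobian $|\Delta(u_1,\dots,u_m)|$. Since $F\mapsto(A,B)$ is affine, the $u_j$ form the ensemble above with $\beta=2$, and $(w_j)$ is independent of them and uniform on the simplex.

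The $k$th power sum of the roots of $A$ is $Y_k+b(-1)^k$. These power sums therefore converge to independent normal variables with means 0 and variances $k$. Finally,
$$\frac FA=1+\frac12\sum_{l\ge1}z^l\sum_jw_j\,2\cos l\theta_j .$$
Given the $u_j$, the $l$th inner sum has mean $O((1+|Y_l|)/m)$ and variance $O(1/m)$. So each fixed Taylor coefficient of $\log(F/A)$ tends to 0 in probability. This proves Case D. ∎

## 6. Proof of Theorem B

We work in the coordinates $t$. Let $\Lambda$ be the set of all monic integer polynomials of degree $n$ that satisfy the congruence conditions. Let $\Gamma$ be one of $\Lambda$, $T\Lambda$, $T^{-1}\Lambda$, and let $\Gamma_k$ be its projection to the first $k$ coordinates.

Over each point of $\Gamma_{k-1}$, the last coordinate of $\Gamma_k$ ranges over an arithmetic progression. Its spacing $d_k$ does not depend on the point, and
$$d_k=(1+O(n\tau))\delta_k\quad(k\le n-J),\qquad d_k=(1+O(n\tau))M\delta_k\quad(k>n-J).$$

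Let $\psi(x)=\varepsilon^{-1}\max(0,1-|x|/\varepsilon)$. Its Fourier transform satisfies $0\le\hat\psi\le1$ and $\frac1{2\pi}\int\hat\psi=1/\varepsilon$. For $d>0$ and real $x$,
$$\Big|d\sum_m\psi(x+md)-1\Big|\le\frac d\varepsilon,\qquad\sum_m\hat\psi\Big(x+\frac{2\pi m}d\Big)\le1+\frac d\varepsilon. \tag{13}$$
The first inequality holds because $\psi$ is unimodal. The second follows from the first by Poisson summation.

For $U\in\{K,K^*\}$, define
$$p_k(x)=\mathbb E\Big[\mathbf 1_U\prod_{l\le k}\psi(x_l-t_l)\Big]=\frac1{(2\pi)^k}\int_{\mathbb R^k}\chi_U(\xi)\,e^{-i\xi\cdot x}\prod_{l\le k}\hat\psi(\xi_l)\,d\xi \tag{14}$$
and
$$S_k(\Gamma)=d_1\cdots d_k\sum_{\lambda\in\Gamma_k}p_k(\lambda).$$
The function $p_k$ is supported in the cube $[-3n,3n]^k$, and
$$d_1\cdots d_k\,\#\big(\Gamma_k\cap[-3n,3n]^k\big)\le(Cn)^k. \tag{15}$$

We claim that, for each choice of $\Gamma$ and $U$,
$$S_n(\Gamma)=\Theta_n+o(1). \tag{16}$$
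Put $L=\lfloor n^{3/4}\rfloor$ and $k_0=\lceil\log^2n\rceil$.

**Step 1: the coordinates $k>L$.** By (13), $|S_k-S_{k-1}|\le(d_k/\varepsilon)S_{k-1}$. Since $\sum_{k>L}d_k/\varepsilon\to0$, we get $S_n=(1+o(1))S_L$.

**Step 2: the coordinates $k_0<k\le L$.** Apply Poisson summation in the last variable of (14). The zero frequency gives $p_{k-1}$. Every other frequency satisfies $|\xi_k|\ge2\pi/d_k\ge R^k/k$. Hence, by (13), for all $\lambda\in\mathbb R^{k-1}$ and $x\in\mathbb R$,
$$\Big|d_k\sum_mp_k(\lambda,x+md_k)-p_{k-1}(\lambda)\Big|\le C\varepsilon^{-k}\sup_{|\xi_k|\ge R^k/k}|\chi_U(\xi)|.$$
Summing over $\lambda\in\Gamma_{k-1}$ and using (15), we obtain
$$|S_k-S_{k-1}|\le e^{2kn^{2/3}}\sup_{|\xi_k|\ge R^k/k}|\chi_U(\xi)|.$$
For $k_0<k\le n^{1/10}$, the supremum is at most $Ce^{-n}$ by Lemma 3, because $R^k/(8k^4)\ge n$. For $k>n^{1/10}$, it is at most $e^{-cnk}$ by Lemma 4. Thus $S_L=S_{k_0}+o(1)$.

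**Step 3: removing $T$.** In this step and the next, $k=k_0$. Lemma 3 and (14) give
$$|p_k(x)-p_k(x')|\le n^{Ck}|x-x'|+Ce^{-n}\varepsilon^{-k}. \tag{17}$$

The maps $T^{\pm1}$ act on the first $k$ coordinates, and they move any point of $[-3n,3n]^k$ by at most $\tau n^{Ck}$. Indeed, at such a point $1+\sum_{l=1}^kb_lz^l$ is majorized coefficientwise by $(1-z)^{-3n}$. It is therefore within $1/3$ of 1 on $|z|\le1/(12n)$. Multiplying the $b_l$ by factors $1+O(n\tau)$ changes its logarithm on that disc by $O(n\tau)$. Cauchy's estimate then bounds the change in each $t_l$.

Only those $\lambda\in\Lambda_k$ for which $\lambda$ or its image lies in the cube contribute to $S_k(T^{\pm1}\Lambda)-S_k(\Lambda)$. By (15) and (17),
$$S_k(T^{\pm1}\Lambda)=(1+o(1))S_k(\Lambda)+O\big(\tau n^{Ck}+e^{-n/2}\big).$$
The last term is $o(1)$, since $\tau n^{Ck}=\exp(-n^{1/20}+O(\log^3n))$.

**Step 4: the theta series.** Poisson summation on the affine lattice (6) gives
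$$S_k(\Lambda)=\sum_{f\in\mathcal M_k}e^{2\pi inf_0}\,\chi_U(2\pi\mathbf f)\prod_{l=1}^k\hat\psi(2\pi f_l).$$
It applies because $p_k$ is continuous with compact support and, by (13),
$$\sum_{f\in\mathcal M_k}\prod_{l=1}^k\hat\psi(2\pi f_l)\le(C/\varepsilon)^k.$$

For each $f\ne0$, apply Lemma 3 with $\deg f$ in place of $k$. The terms $Ce^{-n}$ contribute $o(1)$ in total. The remaining majorant $C\exp(-c|\mathbf f|/(\deg f)^3)$ is independent of $n$ and is summable over $\mathcal M\setminus\{0\}$, by (7).

For fixed $f$, the product of the $\hat\psi$ tends to 1. By Lemmas 1 and 5,
$$\chi_U(2\pi\mathbf f)\to\exp\Big(2\pi i\sum_{l\ge1}\mu_lf_l-2\pi^2\sum_{l\ge1}\sigma_l^2f_l^2\Big).$$
Pairing $f$ with $-f$, we conclude that $S_k(\Lambda)=\Theta_n+o(1)$. This proves (16).

**Step 5: removing the smoothing.** Put $\Psi(x)=\prod_{l\le n}\psi(x_l)$. Parts 2 and 1 of Lemma 2 give, respectively,
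$$\#(\Lambda\cap K^*)\le\sum_{\lambda\in T\Lambda}\int_K\Psi(\lambda-t)\,dt,\qquad\#(\Lambda\cap K)\ge\sum_{\lambda\in T^{-1}\Lambda}\int_{K^*}\Psi(\lambda-t)\,dt.$$
The volume of $K$ in the coordinates $t$ is $V_n\delta_1\cdots\delta_n$. By (16), both right sides equal $(\Theta_n+o(1))M^{-J}V_n$. By Lemma 1, the two left sides differ by $o(V_n)$. This proves the asymptotic formula.

**Step 6: reducible polynomials.** The formula with $J=0$ shows that, for every $d\ge1$, there are at most $CV_d$ monic integer polynomials of degree $d$ with all roots in $\Sigma$. By (2), the number of reducible ones of degree $n$ is at most
$$C\sum_{1\le d\le n/2}V_dV_{n-d}\le CV_n\sum_{d\ge1}\big(2nR^{-n/2}\big)^d=o(V_n).\qquad∎$$

## 7. Proof of Theorem A

Take Case I with $x_0=0$, $R=\sqrt q$ and $n=g$. Then $V_g=v_gq^{g(g+1)/4}$.

### The constant

The Dickson polynomial $q^{n/2}\phi_n(x/\sqrt q)$ has integer coefficients, and for it $t_1=\dots=t_n=0$. By (6), $nf_0\in\mathbb Z$ whenever $f\in\mathcal M$ and $n\ge\deg f$. Hence $f_0\in\mathbb Z$, and $\Theta_n=\Theta(q)$ does not depend on $n$.

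For $f=uM_1+u'M_2$, we have $f_1=\sqrt q\,(u-u'/2)$ and $f_2=qu'/2$. The corresponding term of (3) has modulus at most
$$\exp\big(-4\pi^2\big[q(u-u'/2)^2+q^2u'^2/2\big]\big).$$
The terms with $u'=0$ and $|u|\le1$ sum to $1+2e^{-4\pi^2q}$. Since $q\ge2$, all other terms of $\Theta^{(2)}_n$ have total modulus at most $4.1e^{-5\pi^2q}$.

The right side of (8) is at most $2.1e^{-4\pi^2q^k/k}$. Its sum over $k\ge3$ is less than $0.1e^{-5\pi^2q}$. This proves the stated estimate for $\Theta(q)$.

### Honda–Tate theory

We use the following form of the Honda–Tate theorem [WM].

- An isogeny class of dimension $g$ is determined by its Frobenius polynomial. This has the form $W(X)=X^gP(X+q/X)$, with $P\in\mathbb Z[x]$ monic and all roots of $P$ in $[-2\sqrt q,2\sqrt q]$.
- Suppose a polynomial $W$ of this form is irreducible and has no real root. Then it is a Frobenius polynomial if and only if $a\mid\operatorname{ord}_pH(0)$ for every monic irreducible factor $H$ of $W$ over $\mathbb Q_p$. In that case the isogeny class is simple.

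If $P$ is irreducible and $g\ge3$, its roots lie in the open interval. Each root of $W$ is then nonreal and quadratic over a real field of degree $g$, so $W$ is irreducible. By Theorem B, reducible $P$ account for only $o(V_g)$ classes.

Let $s$ be the order of vanishing of $P\bmod p$ at 0. By Hensel's lemma, $P=DD_1$ with $D,D_1\in\mathbb Z_p[x]$ monic, $D\equiv x^s\pmod p$, and $D_1(0)$ a unit. The roots of $W$ coming from $D_1$ have valuation $0$ or $a$. So for irreducible $P$, the Honda–Tate condition says exactly that $D\in\mathcal H_s$. The polynomial $W$ has $g-s$ unit roots, so the $p$-rank is $g-s$.

### The distribution of $D$

Fix $s\ge0$, $j\ge1$, and a monic $D_0\equiv x^s\pmod p$. Consider the condition
$$\deg D=s,\qquad D\equiv D_0\pmod{p^j}. \tag{18}$$

This condition depends only on $P$ modulo $(p^j,x^{sj+1})$. Indeed, in $(\mathbb Z/p^j)[[x]]$ the ideal $(P)=(D)$ contains $x^{sj}$. Adding a multiple of $x^{sj+1}$ to $P$ therefore multiplies $P$ by a unit. The ideal determines $D\bmod p^j$, as the characteristic polynomial of $x$ on the quotient.

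By Theorem B, the limiting proportion of $P$ satisfying (18) equals the Haar measure of (18) among monic $p$-adic polynomials of any large degree. The map $(D,D_1)\mapsto DD_1$ is injective and preserves Haar measure, because its Jacobian is the resultant, which is a unit. So the proportion is $(1-1/p)p^{-sj}$.

Thus the law of $D$ converges weakly to $1-1/p$ times Haar measure on $\bigsqcup_s(p\mathbb Z_p)^s$. The limit has total mass $\sum_s(1-1/p)p^{-s}=1$, so no mass escapes to large $s$.

By Krasner's lemma, membership in $\mathcal H_s$ is locally constant wherever $X^sD(X+q/X)$ has nonzero discriminant. The boundary of $\mathcal H_s$ therefore has measure zero. It follows that the proportion of $P$ with $D\in\mathcal H_s$ tends to $\kappa_{q,s}$, and the proportion with $D\in\bigcup_s\mathcal H_s$ tends to $\kappa_q$.

There are $(\Theta(q)+o(1))V_g$ polynomials $P$ in all, and all but $o(V_g)$ of them are irreducible. Hence $m_q(g)$ and $s_q(g)$ both equal $(\kappa_q\Theta(q)+o(1))V_g$, and the number of classes of $p$-rank $g-s$ is $(\kappa_{q,s}\Theta(q)+o(1))V_g$. ∎
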